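# Subgraphs Satisfying MSO Properties That Are Unions of $k$ Shortest Paths in Arbitrary Digraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in an arbitrary $n$-vertex digraph with positive edge lengths one can count, in time $f(\varphi,k)\cdot n^{O(k\log k)}$, the subgraphs that satisfy a monadic second order sentence $\varphi$ and are the union of $k$ shortest directed paths with prescribed ends. Earlier metatheorems for unions of $k$ paths need bounded zig-zag number or bounded directed tree-width. Ours needs no width bound. In particular, the directed $k$ disjoint shortest paths problem can be solved in time $n^{O(k\log k)}$. This answers a question of Eilam-Tzoreff from 1998, which to our knowledge was open for every $k\ge 3$. It also lowers the exponent $O(k\cdot k!)$ known for undirected graphs. We prove that our exponent is optimal unless a conjecture of Marx on constraint satisfaction fails.

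## 1 Introduction

The theorems of Courcelle [5] and of Arnborg, Lagergren and Seese [2] handle monadic second order properties on graphs of bounded tree-width. They have no full analogue for directed width measures, because acyclic digraphs already encode hard instances. De Oliveira Oliveira [7] obtained a partial analogue by counting only subgraphs that are unions of $k$ directed paths. His algorithm needs a *$z$-topological ordering*, in which every directed path enters or leaves each prefix at most $z$ times in total. He later extended it to bounded directed tree-width [8]. Some hypothesis is necessary, since finding two disjoint paths in a digraph is NP-hard [10].

We show that the hypothesis can be moved from the digraph to the paths: if the paths are shortest, the digraph may be arbitrary.

Let $G=(V,E)$ be a digraph on $n$ vertices, without loops or parallel edges, with a positive rational length on each edge. Let $(s_1,t_1),\dots,(s_k,t_k)$ be $k\ge2$ pairs of vertices with $s_i\ne t_i$. Vertices and edges may carry labels from a finite set, and the terminals are marked by labels. Sentences of $\mathrm{MSO}_2$ may quantify over sets of vertices and sets of edges. A *weighting* is a function $w:E\to\mathbb Q$, unrelated to the lengths. The weight of a subgraph is the sum of the weights of its edges. Running times count arithmetic operations on numbers of polynomial bit length.

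**Theorem 1 (Main Theorem).** *There is a computable function $f$ with the following property. Given $G$, the terminal pairs, a weighting $w$, a number $\nu$ and an $\mathrm{MSO}_2$ sentence $\varphi$, one can count in time $f(\varphi,k)\cdot n^{O(k\log k)}$ the subgraphs $H$ of $G$ such that*

1. *$H\models\varphi$;*
2. *$H=P_1\cup\dots\cup P_k$, where $P_i$ is a shortest $s_i$–$t_i$ path of $G$;*
3. *$H$ has $\nu$ vertices;*
4. *$H$ has minimum weight subject to 1–3.*

*If such a subgraph exists, one can be found within the same time.*

The paths in condition 2 may overlap. Requiring them to be disjoint gives the principal consequence.

**Theorem 2.** *In time $n^{O(k\log k)}$ one can decide whether there are pairwise vertex-disjoint paths $P_1,\dots,P_k$, with $P_i$ a shortest $s_i$–$t_i$ path. One can also find and count such tuples. The same holds for edge-disjoint paths, and for undirected graphs.*

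## 2 Applications

Proofs of the two corollaries below are in Appendix A.

**Corollary 3.** *For fixed $k$, each of the following can be found in time $n^{O(k\log k)}$, if it exists:*

1. *for $w\ge0$, a lightest subgraph that preserves the $k$ distances from $s_i$ to $t_i$;*
2. *shortest $s_i$–$t_i$ paths that together cover as many vertices as possible;*
3. *shortest $s_i$–$t_i$ paths with every vertex on at most $c$ of them;*
4. *shortest $s_i$–$t_i$ paths whose union, with orientations ignored, lies in a fixed minor-closed class.*

The paths may also be slightly longer than shortest. Call the length of $P_i$ minus the distance from $s_i$ to $t_i$ its *excess*.

**Corollary 4.** *For positive integer lengths, one can decide in time $n^{O((k+b)\log(k+b))}$ whether there are vertex-disjoint $s_i$–$t_i$ paths of total excess at most $b$.*

The paths may even be shortest for different length functions. If these differ by a factor of at most $z$ on every edge, the exponent becomes $O(z^2k\log(zk))$. This follows from Proposition 6 and Theorem 12.

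## 3 Overview of the Proof of Theorem 1

We replace the single ordering of [7] by $k$ orderings. Place each vertex in $\mathbb Q^k$ at its vector of distances from $s_1,\dots,s_k$, and consider an axis-parallel box whose longest side is $R$.

Along $P_i$, coordinate $i$ grows exactly as fast as the length travelled. So the $k$ paths have total length at most $kR$ inside the box. No coordinate grows faster than the length travelled. Hence a random cut across the longest side is crossed upwards by at most $k$ edges on average.

Section 5 sets up this geometry. In Section 6 we cut boxes recursively and prove that only $O(k\log k)$ edges of the paths cross the boundary of any box (Theorem 10). The main difficulty is to stop crossings made at different scales from piling up.

The cuts depend on the unknown paths, but there are only $n^{O(k)}$ boxes. In Section 7 a dynamic program runs over all of them (Theorem 12). A solution has many decompositions, so we attach signs that make their total contribution equal to one.

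## 4 Comparison With Existing Work

The metatheorems of [7, 8] restrict the digraph and allow all paths. Theorem 1 restricts the paths and allows all digraphs. The settings meet in acyclic digraphs. If $v_1,\dots,v_n$ is a topological ordering and the edge $(v_a,v_b)$ has length $b-a$, then every path is shortest.

Eilam-Tzoreff [9] introduced the disjoint shortest paths problem, solved the undirected case $k=2$, and asked about the remaining fixed values of $k$ in graphs and digraphs. Bérczi and Kobayashi [4] solved the directed case $k=2$, as well as planar digraphs for fixed $k$. Akmal, Vassilevska Williams and Wein [1] gave a much faster algorithm for $k=2$.

For undirected graphs with unit lengths, Lochet [13] proved polynomial time solvability for every fixed $k$. Bentert, Nichterlein, Renken and Zschoche [3] improved the time to $n^{O(k\cdot k!)}$. We know of no earlier polynomial algorithm for three paths in general digraphs.

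Several of our tools are borrowed. The embedding by distances from the sources is the viewpoint of [3]. Dynamic programming over recursively cut boxes is familiar from geometric optimization [16]. Lemma 9 is a region-growing argument in the style of Leighton and Rao [12] and Seymour [19]. Logical types are used in the standard way [6, 14]. The new structural ingredient is Theorem 10.

Can the hypotheses or the exponent be improved? Lengths cannot be allowed to vanish, as the problem would then include two disjoint directed paths [10]. The Exponential Time Hypothesis excludes time $f(k)\cdot n^{o(k)}$ [3]. The remaining logarithm is explained by the following reduction, proved in Appendix B.

**Theorem 5.** *Suppose that the existence of $k$ vertex-disjoint shortest paths in digraphs with unit lengths can be decided in time $f(k)\cdot n^{o(k\log k)}$. Then there is a class of graphs of unbounded tree-width such that every binary constraint satisfaction instance $I$ whose constraint graph $X$ lies in the class can be solved in time $f'(X)\cdot|I|^{o(\mathrm{tw}(X))}$.*

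Marx [15] conjectured that no such class exists.

## 5 Coherent Potentials and Boxes

For functions $\pi_1,\dots,\pi_k:V\to\mathbb Q$ and an edge $e=(u,v)$, put $\Delta_j(e)=\pi_j(v)-\pi_j(u)$. Let $z\ge1$ be an integer. These *potentials*, together with edge sets $E_1,\dots,E_k\subseteq E$, form a *$z$-coherent family* if

$$\Delta_i(e)>0\quad\text{and}\quad\Delta_j(e)\le z\,\Delta_i(e)\qquad\text{for all } i,j \text{ and all } e\in E_i. \tag{1}$$

Thus $E_i$ is acyclic, and along $E_i$ no potential rises much faster than $\pi_i$. Potentials may fall arbitrarily fast. A *system* is a tuple $P=(P_1,\dots,P_k)$ in which $P_i$ is an $s_i$–$t_i$ path with edges in $E_i$.

**Proposition 6.** *Let $\ell_1,\dots,\ell_k$ be positive length functions with $\ell_j\le z\ell_i$ for all $i,j$. In polynomial time one can compute a $z$-coherent family whose systems are exactly the tuples in which each $P_i$ is an $\ell_i$-shortest $s_i$–$t_i$ path.*

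*Proof.* Let $\pi_j$ be the $\ell_j$-distance from $s_j$. Give all unreachable vertices a common value larger than every finite distance. Then $\Delta_j\le\ell_j$ on every edge. Let $E_i$ consist of the edges with $\Delta_i=\ell_i$. This gives (1). The values $\Delta_i$ sum to $\pi_i(t_i)$ along any $s_i$–$t_i$ path, so the path is $\ell_i$-shortest exactly when it lies in $E_i$. ∎

Fix a $z$-coherent family. A *box* is a set of the form

$$\{v\in V: a_j<\pi_j(v)\le b_j\text{ for all } j\}.$$

There are at most $(n+1)^{2k}$ boxes. The *spread* of a nonempty set $X\subseteq V$ is

$$\mathrm{sp}(X)=\max_j\big(\max_X\pi_j-\min_X\pi_j\big).$$

Now fix a system $P$. A *step* is a pair $(i,e)$ with $e\in P_i$, and its *volume* is $\Delta_i(e)$. For $U\subseteq V$, a step is *inner* if both its ends lie in $U$, and is a *boundary step* if exactly one does. Let $\partial U$ be the set of boundary steps, and let $\mu(U)$ be the total volume of the inner steps. Since $\pi_i$ increases along $P_i$,

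$$\mu(U)\le k\cdot\mathrm{sp}(U). \tag{2}$$

We measure zig-zagging by the number of times a path leaves $U$ and comes back. A *gap* of $U$ is a subpath of some $P_i$ that has at least two edges, both ends in $U$, and no other vertex in $U$. Let $g(U)$ be the number of gaps, summed over all $i$. At most $g(U)+k$ steps leave $U$, and at most $g(U)+k$ enter it.

For $X\subseteq V$, obtain $P[X]$ by trimming each $P_i$ to the subpath between its first and last vertex in $X$. Paths that miss $X$ are discarded. Let $g(U,X)$ count the gaps of $U$ that survive in $P[X]$. Then $g(U,X)\le g(U)$ and $g(U,U)=g(U)$.

**Lemma 7.** *If $\mathrm{sp}(X)\le\rho$, then for each $j$ the values of $\pi_j$ on $P[X]$ lie in an interval of length $3z\rho$.*

*Proof.* Let $u,u'$ be the ends of the trimmed path $P_i$, and let $v$ lie between them. The total volume from $u$ to $u'$ is at most $\rho$. By (1), $\pi_j(v)\le\pi_j(u)+z\rho$ and $\pi_j(u')\le\pi_j(v)+z\rho$. So $\pi_j(v)$ is within $z\rho$ of the range of $\pi_j$ on $X$. Finally, $(2z+1)\rho\le 3z\rho$. ∎

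The *cut* of a box $U$ at $\theta$ in coordinate $j$ is $L=\{v\in U:\pi_j(v)\le\theta\}$. A step *climbs* $L$ if it goes from $L$ to $U\setminus L$. Let $\mathrm{up}(L)$ be the number of such steps. A *slab* is a set $L'\setminus L$, where $L\subset L'$ are cuts in the same coordinate. We allow $L=\emptyset$ and $L'=U$, which no step climbs. Cuts and slabs are boxes.

**Lemma 8.** *Let $U'=L'\setminus L$ be a slab of $U$. Then $g(U',X)-g(U,X)$ is at most the number of steps of $P[X]$ that climb $L$ plus the number that climb $L'$.*

*Proof.* Consider a gap of $U'$ in $P[X]$. If it leaves $U$, it contains a gap of $U$. Otherwise it visits $L$ or $U\setminus L'$. In the first case it must climb $L$ to return. In the second it climbed $L'$ on the way out. Distinct gaps of $U'$ have no step in common, so nothing is charged twice. ∎

## 6 Decomposing a System of Paths

Put

$$\lambda=13z,\qquad D=\lceil\log_2(1+8zk\lambda)\rceil,\qquad M=32z\lambda kD,\qquad\beta=14M.$$

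Thus $\beta=O(z^2k\log(zk))$.

A *decomposition* of $P$ is a rooted tree of nonempty boxes. Each node inherits from its parent a *frame* $(R,m)$, consisting of a scale $R$ and a point $m\in\mathbb Q^k$. The root is $V$, with frame $(\lambda\cdot\mathrm{sp}(V),0)$. A node $U$ of spread zero is a leaf. Every other node is processed as follows.

1. **Renewal.** If $\mathrm{sp}(U)\le R/\lambda$, replace $R$ by $\mathrm{sp}(U)$. Also replace each $m_j$ by the lower median of $\pi_j$ over the tails of the steps leaving $U$, counted with multiplicity. Use $0$ if there are no such steps.

2. **Window.** Put $r=R/\lambda$. Take the least $j$ for which the range $[a,b]$ of $\pi_j$ on $U$ has length greater than $r$. Let $I=[a,a+r/4)$ if $m_j\ge(a+b)/2$, and let $I=[b-r/4,b)$ otherwise.

3. **Good cuts.** The *candidate* cuts are those at some $\theta\in I$ in coordinate $j$. With $\alpha=16z\lambda D/R$, a candidate $L$ is *good* if
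$$\mathrm{up}(L)\le\alpha\cdot\min\{\mu(U)-\mu(L),\ \mu(U)-\mu(U\setminus L)\}. \tag{3}$$

4. **Split.** Choose any nonempty set $S$ of good cuts. The children are the $|S|+1$ slabs into which $S$ divides $U$. They inherit the current frame.

The only freedom lies in the choice of $S$. Candidate cuts are nonempty proper subsets of $U$, so the process terminates. We always have $\mathrm{sp}(U)\le R$. Moreover,

$$|\theta-m_j|>r/4\qquad\text{for every }\theta\in I. \tag{4}$$

**Lemma 9.** *Every node that is not a leaf has a good cut.*

*Proof.* Write $I=[c,c+h)$, where $h=R/(4\lambda)$, and let $L_\theta$ be the cut at $\theta$. Define

$$\Phi(\theta)=\int_c^\theta\mathrm{up}(L_x)\,dx,\qquad\Gamma=\Phi(c+h).$$

By (1), an inner step climbs $L_x$ for a set of values $x$ of measure at most $z$ times its volume. Steps contributing to $\Phi(\theta)$ have their tail in $L_\theta$. Steps contributing to $\Gamma-\Phi(\theta)$ have their head outside $L_\theta$. Hence

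$$\Phi(\theta)\le z\big(\mu(U)-\mu(U\setminus L_\theta)\big),\qquad\Gamma-\Phi(\theta)\le z\big(\mu(U)-\mu(L_\theta)\big).$$

Also $\Gamma\le z\mu(U)\le zkR$, by (2).

Suppose that no cut is good. Since $\alpha/z=4D/h$, throughout $I$ we have

$$\mathrm{up}(L_\theta)>\frac{4D}{h}\min\{\Phi(\theta),\Gamma-\Phi(\theta)\}.$$

In particular, the integer $\mathrm{up}(L_\theta)$ is at least $1$.

Assume first that $\Phi(c+h/2)\le\Gamma/2$. On the first half of $I$, the piecewise linear function $\Phi$ satisfies $\Phi'\ge1$ and $\Phi'\ge(4D/h)\Phi$. The first inequality gives $\Phi(c+h/4)\ge h/4$. The second then gives

$$\Gamma/2\ge\Phi(c+h/2)\ge(h/4)e^D.$$

Thus $\Gamma>(h/2)\cdot8zk\lambda=zkR$, a contradiction. If $\Phi(c+h/2)>\Gamma/2$, apply the same argument to $\Gamma-\Phi$ from the right end of $I$. ∎

**Theorem 10.** *In every decomposition of every system, each node $U$ satisfies $|\partial U|\le\beta$.*

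*Proof.* Let $U_0$ be a node at which the frame is renewed. Let $(R,m)$ be its new frame, and put $r=R/\lambda$. The *phase* of $U_0$ consists of $U_0$ and the descendants $U$ such that no renewal occurs strictly between $U_0$ and $U$. Every node belongs to a phase.

**The cost of one phase.** Let $U'=L'\setminus L$ be a child of $U$. Since $U'\subseteq U\setminus L$ and $U'\subseteq L'$, condition (3) gives

$$\mathrm{up}(L)+\mathrm{up}(L')\le2\alpha\big(\mu(U)-\mu(U')\big).$$

Along a branch within the phase, these bounds telescope to at most $2\alpha\mu(U_0)\le2\alpha kR=M$. By Lemma 8, every $U$ in the phase and every $X$ satisfy

$$g(U,X)\le g(U_0,X)+M. \tag{5}$$

The term $M$ can be omitted if no step of $P[X]$ climbs a cut used between $U_0$ and $U$.

**An invariant across phases.** We prove that every renewing node $U_0$ satisfies:

- (A) $g(U_0)\le5M$;
- (B) $g(U_0,X)\le4M$ whenever $\mathrm{sp}(X)\le\mathrm{sp}(U_0)/\lambda$.

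The root has no gaps, so it satisfies both. Assume that they hold for $U_0$, and let $U\neq U_0$ be a renewing node in its phase. Then $\mathrm{sp}(U)\le r$. Applying (5) and (B) with $X=U$ gives

$$g(U)=g(U,U)\le4M+M.$$

This is (A) for $U$.

To prove (B) for $U$, let $\mathrm{sp}(X)\le\mathrm{sp}(U)/\lambda\le r/\lambda$. By Lemma 7, the values of $\pi_j$ on $P[X]$ lie in an interval $J_j$ of length $3zr/\lambda<r/4$. There are two cases.

*Case 1: $m_j\in J_j$ for every $j$.* If a step of $P[X]$ climbed a cut at $\theta$ in coordinate $j$, then $\theta$ would lie in $J_j$. For the cuts used between $U_0$ and $U$, this contradicts (4). Therefore $g(U,X)\le g(U_0,X)\le4M$.

*Case 2: some $J_j$ lies strictly on one side of $m_j$.* Each gap of $U_0$ starts with its own step leaving $U_0$. There are at most $g(U_0)+k\le6M$ such steps. At most half of them have their tail strictly on a given side of the median $m_j$. Hence $g(U_0,X)\le3M$, and (5) gives $g(U,X)\le4M$.

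This proves the invariant. By (A) and (5), every node has at most $6M$ gaps. So it has at most $12M+2k\le\beta$ boundary steps. ∎

The *sign* of a decomposition is the product of $(-1)^{|S|-1}$ over its non-leaf nodes.

**Lemma 11.** *The signs of all decompositions of a system sum to $1$.*

*Proof.* We show by induction on $|U|$ that the signed number of ways to complete the tree below a node $U$ is $1$. This is clear at a leaf. At any other node, let $p$ be the number of good cuts, so $p\ge1$ by Lemma 9. By induction the signed number is $\sum_{q=1}^p\binom pq(-1)^{q-1}=1$. ∎

## 7 Counting Systems Satisfying a Given MSO Property

**Fragments.** Let $U\subseteq V$. A *$U$-fragment* is a set $F$ of pairs $(i,e)$, where $e\in E_i$ has at least one end in $U$, that obeys flow conservation in $U$. This means that for each $i$ and each $v\in U$, the number of pairs of index $i$ leaving $v$ minus the number entering $v$ is $[v=s_i]-[v=t_i]$. Since each $E_i$ is acyclic, the $V$-fragments are exactly the systems.

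We use the terms step, boundary and volume for fragments as before. By flow conservation,

$$\mu(U)=\sum_{(i,(u,v))\text{ leaving }U}\pi_i(u)-\sum_{(i,(u,v))\text{ entering }U}\pi_i(v)+\sum_{i:\,t_i\in U}\pi_i(t_i)-\sum_{i:\,s_i\in U}\pi_i(s_i). \tag{6}$$

So the boundary determines the volume.

Let $U_1,U_2$ be disjoint. Fragments on them are *compatible* if they contain the same steps between $U_1$ and $U_2$. Their union is then a $(U_1\cup U_2)$-fragment, whose boundary is the symmetric difference of the two boundaries. Every $(U_1\cup U_2)$-fragment arises in this way exactly once. The *weight* of a $U$-fragment is the total weight of its edges with tail in $U$, each edge counted once. Weights add under unions.

**Types.** Fix an ordering of $E$. A $U$-fragment $F$ defines a relational structure whose elements are the edges of $F$ and their ends in $U$. Its relations record:

- heads, tails and labels;
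- for each $i$, whether $e\in E_i$ and whether $(i,e)\in F$;
- the order $\prec$ between edges that have a common tail in $U$.

The boundary edges are named by constants, in increasing order. For a system, this structure is $P_1\cup\dots\cup P_k$ with the individual paths marked.

The *$q$-type* of a structure is the set of monadic second order sentences of quantifier rank at most $q$ that it satisfies. We use the standard composition theorem [6, 14]. For a fixed vocabulary and a bounded number of constants, the number of $q$-types is computably bounded. Moreover, suppose that a structure is obtained from two others by disjoint union, identification of constants, and renaming or forgetting of constants. Then its $q$-type is computable from their $q$-types.

The union of compatible fragments is such an operation. Define the *profile* of a fragment to be its $q$-type together with its number of vertices. The boundaries and profiles of two compatible fragments then determine the profile of their union.

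**Theorem 12.** *Given a $z$-coherent family, a weighting, a number $\nu$ and a sentence $\psi$ in the above vocabulary, one can count the minimum-weight systems among those that satisfy $\psi$ and have $\nu$ vertices. One can also find such a system if there is one. The time is $f(\psi,k,z)\cdot n^{O(z^2k\log(zk))}$.*

*Proof.* Let $q$ be the quantifier rank of $\psi$.

The rules of Section 6 at a node $U$ refer only to its frame and to the $U$-fragment. So they also define decompositions of an arbitrary $U$-fragment, starting from a given frame. Call a decomposition *narrow* if every node and every chosen cut has at most $\beta$ boundary steps.

Every decomposition of a system is narrow. For nodes this is Theorem 10. A chosen cut $L$ is itself a node in another decomposition, obtained by choosing $S=\{L\}$ at that point.

**The table.** We compute with pairs $(x,y)\in(\mathbb Q\cup\{\infty\})\times\mathbb Z$. A sum keeps the pair with smaller $x$, adding the second components in a tie. The product is $(x,y)(x',y')=(x+x',yy')$. Multiplication distributes over addition. The empty sum is $(\infty,0)$, and negation means multiplication by $(0,-1)$. A fragment together with a decomposition has *value* (weight, sign).

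For a box $U$, an inherited frame, a boundary $B$ of size at most $\beta$ and a profile $\tau$, let $A(U,B,\tau)$ be the sum of the values over all $U$-fragments with boundary $B$ and profile $\tau$, and all their narrow decompositions. We suppress the frame in the notation and compute entries in order of increasing $|U|$.

If $\mathrm{sp}(U)=0$, then (1) rules out inner steps. The only possible fragment is $B$ itself, and we check it directly.

Otherwise $U$, $B$ and the inherited frame determine the current frame and the candidate cuts $L_1\subset\dots\subset L_p$. Whether $L_a$ is good depends only on $B$ and the boundary $B'$ of $L_a$. Indeed, $B'$ lists the climbing steps, and (6) gives $\mu(U)$ and $\mu(L_a)$. The value $\mu(U\setminus L_a)$ is their difference minus the volume of the steps of $B'$ with both ends in $U$.

Keep $U$, $B$ and the current frame fixed. For tables on two disjoint sets, let $\otimes$ be their convolution. It multiplies entries with compatible boundaries, and adds each product to the entry for the resulting boundary and profile. Results with more than $\beta$ boundary steps are discarded.

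Define tables $T_1,\dots,T_p$ on $L_1,\dots,L_p$ by

$$T_a=A(L_a)-\sum_{b<a}T_b\otimes A(L_a\setminus L_b),$$

erasing every entry whose boundary makes $L_a$ not good. By induction, $T_a$ sums over all chains of good cuts that end in $L_a$, together with fragments and narrow decompositions on the slabs below $L_a$. A chain $S$ receives the additional sign $(-1)^{|S|-1}$. Consequently, $A(U,B,\tau)$ is the entry $(B,\tau)$ of

$$\sum_{a=1}^pT_a\otimes A(U\setminus L_a).$$

**The answer.** Add the root entries with empty boundary whose profiles satisfy $\psi$ and have $\nu$ vertices. Call the result $(x,y)$. Every system has a decomposition, and all its decompositions are narrow. So $x$ is the minimum weight. By Lemma 11, each system of that weight contributes exactly $1$ to $y$. Tracing back terms that attain $x$ yields one such system.

**The running time.** There are at most $(n+1)^{2k}$ boxes and $(kn^2+1)^\beta$ boundaries. Except in the initial frame, $R$ is a difference of two values of one potential, and each $m_j$ is $0$ or a value of $\pi_j$. So there are $(kn)^{O(k)}$ frames. The number of profiles is at most $n+1$ times a computable function of $\psi,k,z$. The work is polynomial in the product of these quantities. There are at most $2^{O(kn^2)}$ pairs of a fragment and a decomposition on any box, so the counters have polynomial bit length. ∎

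**Proof of Theorem 1.** Apply Proposition 6 with $z=1$. It remains to count each subgraph once, although several systems may have the same union.

Two distinct $s_i$–$t_i$ paths in $E_i$ have a first vertex at which they diverge. Compare them by applying $\prec$ to their outgoing edges there. This is a linear order on paths, and it induces a lexicographic order on systems. Both orders are MSO-definable.

Let $\psi$ say that $\varphi$ holds and that no smaller system has the same union. This can be expressed within the union, because the terminals and the sets $E_i$ are marked. Each subgraph satisfying conditions 1 and 2 is the union of exactly one system satisfying $\psi$. Now apply Theorem 12. ∎

**Proof of Theorem 2.** Run the same algorithm without profiles and with zero weights. Every vertex lies in exactly one leaf, and the boundary of that leaf lists all steps at the vertex. So disjointness can be imposed by rejecting leaf fragments in which two paths share a vertex, or an edge. For an undirected graph, use two opposite arcs per edge and regard them as the same edge in this test. The time is $(kn)^{O(k\log k)}$, and we may assume $k\le n^2$. ∎

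## 8 Final Comments

A $z$-topological ordering supplies one sequence of cuts that serves all paths at once. An arbitrary digraph has no such sequence. We have shown that each particular family of shortest paths still has a hierarchy of small cuts, drawn from a collection that is polynomial for fixed $k$. This suffices for model checking, optimization and counting.

Two quantitative questions remain open. The optimality of the exponent $O(k\log k)$ rests on Marx's conjecture, and we have not derived it from the Exponential Time Hypothesis. We also do not know whether the dependence on $z$ in Theorem 12 can be made linear.

## Appendix A: Proofs of Statements from Section 2

**Proof of Corollary 3.** For item 1, every subgraph preserving the distances contains a union of $k$ shortest paths, which is no heavier. Apply Theorem 1 for every $\nu$. For item 2, take the largest feasible $\nu$. Item 3 is a first order property of the marked paths, so Theorem 12 applies. For item 4, a minor-closed class has finitely many excluded minors [18], and excluding a fixed minor is $\mathrm{MSO}_2$-definable [6]. ∎

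**Proof of Corollary 4.** Take the potentials of Proposition 6. The excess of $P_i$ is the sum of the nonnegative integers $\ell(e)-\Delta_i(e)$ over its edges. So at most $b$ edges, over all the paths, lie outside the corresponding sets $E_i$. Guess these edges, the paths they belong to, and their order.

Removing them leaves at most $k+b$ subpaths with known ends. Each is a shortest path between its ends, because it lies in some $E_i$. Replacing it by another shortest path does not change the excess. So we check the total excess of the guess and apply Theorem 2 to these pairs. A subpath consisting of one vertex is handled by forbidding that vertex to the other subpaths in the leaf test. ∎

## Appendix B: Proof of Theorem 5

There are arbitrarily large connected $4$-regular expanders on $N$ vertices with girth $\gamma=\Theta(\log N)$ [17]. They have tree-width $\Omega(N)$ [11].

Take such a graph and orient it along an Euler tour. Delete $k=\Theta(N/\log N)$ edges so that the tour breaks into $k$ trails, each with fewer than $\gamma/2$ edges. Let $X$ be the remaining graph. By the girth bound, each trail is the unique shortest path between its ends in the undirected graph $X$. Deleting an edge lowers tree-width by at most one, so

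$$\mathrm{tw}(X)=\Theta(N)=\Theta(k\log k).$$

Consider a binary constraint satisfaction instance on $X$ with domain size $d$. We build a digraph with one pair $(s_i,t_i)$ per trail.

**Ports.** For each edge of $X$ and each pair of values allowed on it, create a directed edge called a *port*. A *state* of a vertex $v$ consists of a value for $v$ and, on each incident edge, a port that gives $v$ this value. Let $v$ have $p_v\le d^5$ states. If some $p_v$ is zero, reject.

**Rows and columns.** The tour passes through $v$ twice. For the first passage, create one *row* per state. It is a directed path with $p_v$ internal vertices, running from the head of the state's incoming port to the tail of its outgoing port. Where the incoming or outgoing edge was deleted, use the trail's terminal $s_i$ or $t_i$ instead. Create *columns* for the second passage in the same way.

For $a\ne b$, identify internal vertex $b$ of row $a$ with internal vertex $a$ of column $b$. Thus a row and a column are disjoint exactly when they represent the same state. Row and column edges have length $1$. Ports have a common length $\Lambda$, exceeding the total number of row and column edges.

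**Shortest paths.** Suppose that trail $i$ has $h_i$ edges, and put

$$d_i=h_i\Lambda+\sum_{v\text{ on trail }i}(p_v+1).$$

An $s_i$–$t_i$ path of length at most $d_i$ uses at most $h_i$ ports, so it follows trail $i$. Crossing a gadget from the start of a row to the end of a row takes $p_v+1$ row edges, and any column edge adds to the length. The symmetric statement holds for columns. Hence every $s_i$–$t_i$ path has length at least $d_i$. Equality holds exactly when it uses one whole row or column at each passage of the trail.

If some distance differs from $d_i$, reject, since a satisfying assignment would give a path of length $d_i$. Otherwise, vertex-disjoint shortest paths select a single state at each vertex of $X$, and adjacent states share a port. They therefore give a satisfying assignment. Conversely, a satisfying assignment selects such states and gives vertex-disjoint shortest paths.

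Subdividing the ports produces unit lengths and leaves $(Nd)^{O(1)}$ vertices. An algorithm with running time $f(k)\cdot n^{o(k\log k)}$ would therefore solve the instance in time $f'(X)\cdot|I|^{o(\mathrm{tw}(X))}$. ∎
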